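\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}

\begin{document}
\title{A Frobenius method in Fano geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Borisov--Alexeev--Borisov conjecture for globally $F$-regular
Fano varieties, in every dimension and every positive characteristic. For
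varieties that are only Frobenius split we bound the anticanonical degree.
The proof rests on the way the Frobenius trace lowers the orders of poles.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Fano varieties}

Our subject is the boundedness of singular Fano varieties over an
algebraically closed field $k$ of characteristic $p>0$.

\begin{definition}
Let $\epsilon>0$. A normal projective variety $X$ is \textit{of
$\epsilon$-Fano type} if there is an effective $\mathbb Q$-divisor $B$ such
that

i) $-(K_X+B)$ is $\mathbb Q$-Cartier, nef and big,

ii) every prime divisor over $X$ has log discrepancy $\geq\epsilon$ with
respect to $(X,B)$.

\noindent If one can take $B=0$ and $-K_X$ is ample, $X$ is an
\textit{$\epsilon$-lc Fano variety}.
\end{definition}

The Borisov--Alexeev--Borisov conjecture says that the $\epsilon$-lc Fano
varieties of given dimension form a bounded family. The surfaces
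$\mathbb P(1,1,m)$ show the need for $\epsilon$.

\subsection{Frobenius splitting}

\begin{definition}
$X$ is \textit{Frobenius split} if $\cO_X\to\mathrm{Fr}_*\cO_X$ splits. It is
\textit{globally $F$-regular} if, for each effective Weil divisor $G$, the map
$\cO_X\to\mathrm{Fr}^e_*\cO_X(G)$ splits for some $e>0$.
\end{definition}

Global $F$-regularity is the usual counterpart in characteristic $p$ of the
log Fano condition. It holds for projective toric varieties, for Schubert
varieties, and for the reduction of any complex log Fano variety modulo large
primes (see \cite{SS}).

\subsection{The theorem}

\begin{theorem}\label{main}
Fix $n$, $p$ and $\epsilon$. There is a constant $C=C(n,p,\epsilon)$ for which
the following hold in dimension $n$ and characteristic $p$.

i) Let $X$ be Frobenius split and of $\epsilon$-Fano type. Then
\begin{equation*}
\vol(-K_X)\leq C,
\end{equation*}
and $|-mK_X|$ defines a birational map for some $m\leq C$. If $X$ is also an
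$\epsilon$-lc Fano variety, then $(X,\Gamma/C)$ is log canonical for every
effective $\Gamma\sim_{\mathbb Q}-K_X$.

ii) Let $X$ be a globally $F$-regular $\epsilon$-lc Fano variety. Then $-mK_X$
is a very ample Cartier divisor for some $m\leq C$. So these varieties form a
bounded family.

iii) For each $r$, the Frobenius split klt Fano varieties with $rK_X$ Cartier
form a bounded family.
\end{theorem}

In characteristic zero, smooth Fano varieties were bounded by means of
rational curves (see \cite{KMM}). Ran and Clemens \cite{RC} approached the
degrees of singular ones, of Picard number one, through differential
operators. Boundedness was proved for given Cartier index in \cite{HMX} and in
general by Birkar \cite{Bi1,Bi2}; the sharp dependence of the degree on
$\epsilon$ is in \cite{BDY}. In characteristic $p$ the conjecture is known for
toric varieties \cite{BB}, for surfaces \cite{A}, and, by work of J.~Liu and
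X.~Jiang, for threefolds when $p$ is large (see \cite{J}). Stigant \cite{St}
proposed Frobenius splitting as a hypothesis for such results and studied
threefolds. In arbitrary dimension, Luo \cite{Lu} obtains boundedness when a
lower bound for the global $F$-signature is assumed.

The constant in Theorem \ref{main} is not effective, and we say nothing about
varieties that are not split. The proof does not use the minimal model
program, nor resolution of singularities beyond dimension two. As in
\cite{RC}, it starts from sections of $-mK_X$ vanishing to high order at a
general point. The operators we apply to them come from Frobenius, and they
lower the degree. The reader may like to begin with the plan in \S\ref{end}.

\section{The trace and log discrepancies}\label{trace}

Throughout, $X$ is Frobenius split and of $\epsilon$-Fano type, of dimension
$n\geq1$, and $K=k(X)$. The letters $q=p^e,q',q_0,q_1,Q$ denote powers of $p$.
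Valuations are real-valued and trivial on $k$. The trivial valuation is
allowed.

Let $\Tr$ be the Cartier operator on rational $n$-forms (see \cite{BK}). A
form $\eta\neq0$ gives an additive surjection
\begin{equation*}
\tau:K\to K,\qquad \tau(f)=\Tr(f\eta)/\eta,\qquad \tau(g^pf)=g\,\tau(f).
\end{equation*}
If $\eta=dz_1\wedge\dots\wedge dz_n$, each $f\in K$ has a unique expansion
\begin{equation}\label{exp}
f=\sum_{0\leq J_1,\dots,J_n<q}f_J^q\,z^J,\qquad
f_J=\tau^e\bigl(f\,(z_1\cdots z_n)^{q-1}z^{-J}\bigr).
\end{equation}
We call the $f_J$ the \textit{components of $f$ of level $q$}.

In the manner of Canton \cite{Ca}, put, for any valuation $v$,
\begin{equation*}
a_v(\eta)=\frac1{p-1}\sup\{v(f):\tau f=1\}\in\mathbb R\cup\{\infty\}.
\end{equation*}
Applying this to $f/(\tau f)^p$ and iterating, we get
\begin{equation}\label{tr}
q\,v(\tau^ef)\geq v(f)-(q-1)\,a_v(\eta)\qquad(f\in K^*).
\end{equation}
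For no $e$ can $a_v(\eta)$ be replaced here by a smaller number, because
$\tau f=1$ implies $\tau^e(f^{(q-1)/(p-1)})=1$. Clearly
$a_v(g\eta)=a_v(\eta)+v(g)$. A form
$\theta=d\log\zeta_1\wedge\dots\wedge d\log\zeta_n\neq0$ is fixed by $\Tr$, so
$a_v(\theta)\geq0$. For a prime divisor $E$ over $X$, which we identify with
its valuation, local coordinates give $a_E(\eta)=\ord_E\eta+1$.

We write the anticanonical ring as
\begin{equation*}
R=\bigoplus_{m\geq0}R_mu^m\subset K[u],\qquad
R_m=\{f\in K:\dv f\geq m\dv\eta\}.
\end{equation*}
Then $\tau^e(R_{qm+q-1})\subset R_m$. By duality for Frobenius, a splitting of
$X$ is an element
\begin{equation*}
s\in R_{p-1}\quad\text{with}\quad\tau s=1,
\end{equation*}
and we choose one. With $f$ running over the nonzero elements of all $R_m$,
$m>0$, put
\begin{equation*}
\phi(v)=\inf\frac{v(f)}m,\qquad T(v)=\sup\frac{v(f)}m-\phi(v),\qquad
\Phi(v)=a_v(\eta)-\phi(v).
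\end{equation*}
Looking at an affine neighborhood of the center of $v$, one sees that
$\phi(v)$ is finite. The functions $T$ and $\Phi$ do not depend on $\eta$. We
have
\begin{equation}\label{eps}
\Phi(E)\geq\epsilon\quad\text{for every prime divisor $E$ over $X$.}
\end{equation}
Indeed, there is an effective $\Gamma\sim_{\mathbb Q}-(K_X+B)$ with
$\ord_E\Gamma$ as small as we please. If $m(\dv\eta+B+\Gamma)=\dv f$, then
$f\in R_m$, and $a_E(\eta)-\ord_E(f)/m$ is the log discrepancy of $E$ for
$(X,B+\Gamma)$. When $-K_X$ is ample, $\Phi(E)$ is the log discrepancy of $E$
over $X$, and $T(E)$ is the supremum of $\ord_E\Gamma$ over effective
$\Gamma\sim_{\mathbb Q}-K_X$.

\section{Good coordinates on $X$}\label{coord}

Let $h\geq1$ be the least integer such that $|-hK_X|$ defines a separable,
generically finite map onto its image. Choose $D_0\in|-hK_X|$ and
$z_1,\dots,z_n\in H^0(X,D_0)$ with
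\begin{equation*}
\eta=dz_1\wedge\dots\wedge dz_n\neq0.
\end{equation*}
This is our $\eta$ from now on. The Wronskian shows that
$\dv\eta+(n+1)D_0\geq0$. Put
\begin{equation*}
D=\dv\eta+(n+2)D_0,\qquad l=(n+2)h-1,
\end{equation*}
\begin{equation*}
V_t=H^0(X,tD),\qquad V=V_2,\qquad \cA=\bigcup\nolimits_tV_t.
\end{equation*}
Then $z_j\in V_1$, and $z$ is \'etale on $U=X_{\mathrm{reg}}\setminus D$. Let
$\sigma\in R_l$ be a section with divisor $D$. Since
$-(n+1)D\leq\dv\eta\leq D$,
\begin{equation*}
\sigma^tV_t=R_{tl},\qquad \sigma\in R_l\cap R_{l+1},\qquad
R_m\subset V_{(n+1)m}.
\end{equation*}
The next lemma extends to $X$ a familiar property of polynomials (compare
\cite{BMS}).

\begin{lemma}\label{contract}
The components of level $q$ of an element of $V_t$ lie in
$V_{\lceil t/q\rceil+1}$. In particular, they lie in $V$ when $t\leq q$.
\end{lemma}

\begin{proof}
Let $E$ be a prime divisor on $X$, with coefficient $D_E$ in $D$. We have
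$\dv\eta+nD_0\leq D$, so \eqref{exp} and \eqref{tr} give
\begin{equation*}
q\ord_Ef_J\geq-tD_E-(q-1)(D_E+1).
\end{equation*}
Thus the integer $\ord_Ef_J$ is greater than $-(\lceil t/q\rceil+1)D_E-1$.
\end{proof}

It follows that $\cA=k[V]$. As $D$ is big, $K=k(V)$, and so $|-2lK_X|$ defines
a birational map.

\section{Subvarieties of bounded degree}\label{sub}

From here on $X$ stands for a \textit{sequence} of varieties $X_i$, over fields
$k_i$, with the same $n,p,\epsilon$. All objects attached to $X$ are sequences
too. We fix a nonprincipal ultrafilter, take limits along it, and understand
each assertion to hold for almost all $i$. ``Fixed'' means independent of $i$,
``bounded'' means bounded by a fixed number, and $C$ is a fixed positive number
that may change from line to line. A bounded integer is fixed. A quantity which
is bounded for every sequence of auxiliary choices is bounded uniformly in
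those choices.

Let $\Omega$ be an algebraically closed field of infinite transcendence degree
over $k$. A subscript $\Omega$ denotes extension of scalars. For
$x\in U(\Omega)$ let $(\cO_x,\fm_x)$ be the local ring of $U_\Omega$. It is
free over $\cO_x^q$ on the $z^J$. So $f$ lies in the Frobenius power
$\fb^{[q]}$ of an ideal $\fb$ if and only if all $f_J$ lie in $\fb$. Put
\begin{equation*}
W_x(q)=V_\Omega\cap\fm_x^{[q]},
\end{equation*}
a subspace of codimension at most $q^n$, and let $Z_x(q)\subset U_\Omega$ be
its zero set. By Lemma \ref{contract},
\begin{equation}\label{comp}
\text{elements of $V_{q',\Omega}\cap\fm_x^{[qq']}$ have their components of
level $q'$ in $W_x(q)$.}
\end{equation}
In particular,
\begin{equation}\label{trans}
x'\in Z_x(q)\ \Longrightarrow\ Z_{x'}(q')\subset Z_x(qq').
\end{equation}

Now let $x$ be generic over $k$, and use it to identify $K$ with a subfield of
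$\Omega$. The number $d(q)=\dim_xZ_x(q)$ is nondecreasing in $q$. Choose a fixed
$q_0$ for which $d=\lim d(q_0)$ is as large as possible. Then there is an
unbounded $Q$ with $d(q_0Q)=d$. We put
\begin{equation*}
c=n-d,\qquad \kappa=q_0^n,\qquad M=Q/q_0.
\end{equation*}
Thus $\kappa$ is fixed and $M\to\infty$. The following argument is of the kind
used in \cite{HK}.

\begin{lemma}\label{leaf}
Near $x$, both $Z_x(q_0)$ and $Z_x(Q)$ coincide with one irreducible variety
$Z$ of dimension $d$. The field of definition of $Z$ has transcendence degree
$c$ over $k$, and $x$ is a generic point of $Z$ over that field.
\end{lemma}

\begin{proof}
Let $Z$ be a $d$-dimensional component of $Z_x(q_0)$ through $x$, and let $x'$
be a generic point of $Z$ over $\overline{k(x)}$. Then $x'$ is also generic on
$U$ over $k$. Let $Z'$ be a component of $Z_{x'}(Q)$ through $x'$. The smallest
closed set defined over $\overline{k(x)}$ that contains $Z'$ is irreducible and
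contains $Z$. By \eqref{trans} it lies in $Z_x(q_0Q)$, so it equals $Z$. Hence
$Z_{x'}(q_0)=Z_{x'}(Q)=Z$ near $x'$. The field of definition of $Z$ is therefore
algebraic over $k(x')$, and $x'$ is generic on $Z$ over it. This proves the
lemma for $x'$, and an automorphism of $\Omega$ over $k$ carries $x'$ to $x$.
\end{proof}

So $Z$ is smooth at $x$. Let $\fp\subset\cO_x$ be its ideal. By \eqref{comp},
\begin{equation}\label{deep}
W_x(Q)\subset\fp^{[M]}.
\end{equation}

\begin{lemma}\label{thick}
i) $\fp^\kappa\subset W_x(q_0)\cO_x$.

ii) $V_\Omega\cap\fp$ generates $\fp$.

iii) $\dim\bigl(V_{t,\Omega}|_Z\bigr)\leq Ct^d$ for all $t\geq1$.
\end{lemma}

\begin{proof}
Write $W=W_x(q_0)$ and $\fa=W_x(Q)$. Take $q$, not necessarily bounded, with
$\fp^{[q]}\subset\fa\cO_x$. For $0\leq j\leq q/2$ let $\fb_j$ be the ideal
generated by the components of level $q$ of the products of $j$ elements of
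$\fa$. (These are the ideals of \cite{BMS}.) By Lemma \ref{contract} each
$\fb_j$ is generated by elements of $V_\Omega$. Also
\begin{equation*}
\fb_0=\cO_x,\qquad \fp\,\fb_j\subset\fb_{j+1}\subset\fb_j.
\end{equation*}
For every $N$ we have $\fp^{(N+n)q}\subset(\fp^N)^{[q]}$. Since $M\to\infty$,
\eqref{deep} shows that the last $\fb_j$ lies in
$\fp^{nq_0}\subset\fm_x^{[q_0]}$.

The subspaces $(V_\Omega\cap\fb_j)+W$ thus decrease from $V_\Omega$ to $W$, so
they change at most $\kappa$ times. The same is then true of the ideals
$\fb_j+W\cO_x$, each of which contains $\fp$ times the preceding one. This
gives i). The first $\fb_j$ contained in $\fp$ equals $\fp$ generically along
$Z$. This gives ii), as $x$ is generic on $Z$ over a field of definition of
$V_\Omega\cap\fp$.

For iii), let $g_1,\dots,g_c\in V_\Omega$ generate $\fp$, and let $q$ be
arbitrary. Let $f$ run over elements of $V_{q,\Omega}$ that are independent on
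$Z$. The products $g^Jf$ with $0\leq J_1,\dots,J_c<q$ are independent modulo
$\fp^{[q]}$, and they lie in $V_{q',\Omega}$ for some $q'$ with
$q\leq q'\leq Cq$. By \eqref{comp} they are independent modulo
$\fm_x^{[q_0q']}$. So $q^c\dim(V_{q,\Omega}|_Z)\leq(q_0q')^n$.
\end{proof}

Renumber so that $z_1,\dots,z_d$ are \'etale coordinates on $Z$ at $x$. For
fixed $t$, part iii) shows that each $f\in V_{t,\Omega}$ satisfies on $Z$ a
nontrivial relation
\begin{equation}\label{rel}
P(f,z_1,\dots,z_d)=0
\end{equation}
of bounded degree. If $f|_Z\neq0$ we may take $P(0,z)\neq0$. Hence the order of
$f|_Z$ at $x$ is bounded.

\section{Positivity of the base}\label{base}

The varieties $Z$ are the fibers of a rational map, which may be inseparable.

\begin{lemma}\label{fib}
There are a $k$-subspace $\Lambda\subset K$ containing $1$, an element
$b\in K^*$ and a fixed $t_1$ with $b\Lambda\subset V_{t_1}$, such that
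$F=k(\Lambda)$ has transcendence degree $c$ and the following hold.

i) Each $f\in V$ satisfies over $F$ a nontrivial relation of bounded degree
with $z_1,\dots,z_d$. For each fixed $t$, $\dim_FFV_t$ is bounded.

ii) Suppose $c>0$. Let $Y$ be the image of $X$ under the linear system
$\Lambda$, and let $y\in Y(\Omega)$ be the image of $x$. For all large $j$,
depending on $X$, the span $\Lambda^j_\Omega$ of $j$-fold products generates
the jets of order $\leq jM/2$ at $y$.
\end{lemma}

\begin{proof}
Fix $t\geq2$ so that $V_t$ contains the monomials in the relations \eqref{rel}
for all $f\in V$. Orders at $x$ on $Z$ are bounded. So by Lemma \ref{thick} i)
there is a fixed $q_1\geq q_0$ such that, for $f\in V_{t,\Omega}$,
\begin{equation*}
f\in\fp\iff f^\kappa\in W_x(q_0)\cO_x+\fm_x^{[q_1]}.
\end{equation*}

The algebra $\cO_x/\fm_x^{[q_1]}$ has bounded dimension. In its basis $z^J$ the
coordinates of $f$ are the $f_J(x)^{q_1}$. If $f$ lies in a fixed $V_{t'}$,
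these coordinates lie in a fixed $V_{t''}\subset\Omega$. The image of $V_\Omega$
is spanned by boundedly many elements of $V$, and the image of $W_x(q_0)$ is
the part of it that vanishes in $\cO_x/\fm_x^{[q_0]}$. By Cramer's rule, the
ideal generated by this part is defined by linear forms with coefficients in a
fixed $V_{t'}$. We obtain boundedly many operators
\begin{equation*}
\Delta_j(f)=\sum\nolimits_Jc_{jJ}\,\bigl((f^\kappa)_J\bigr)^{q_1},\qquad
c_{jJ}\in V_{t'},
\end{equation*}
such that $f\in V_{t,\Omega}$ lies in $\fp$ exactly when all $\Delta_j(f)$
vanish at $x$. They are additive, and
$\Delta_j(\omega f)=\omega^\kappa\Delta_j(f)$ for $\omega\in\Omega$.

Let $s_1=1,s_2,\dots,s_N\in V_t$ restrict to a basis of $V_{t,\Omega}|_Z$. The
matrix $(\Delta_j(s_{j'}))$ has rank $N$. Let $b$ be a nonzero maximal minor.
Multiplying by the adjugate, we get operators $\Delta'_1,\dots,\Delta'_N$ of the
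same shape with $\Delta'_j(s_{j'})=b\,\delta_{jj'}$. Put $\lambda_j=\Delta'_j/b$.
Then
\begin{equation*}
f|_Z=\sum\omega_js_j|_Z\ \Longrightarrow\ \lambda_j(f)(x)=\omega_j^\kappa.
\end{equation*}
Let $\Lambda$ be the $k$-span of the $\lambda_j(f)$, $f\in V_t$. Then
$b\Lambda$ lies in a fixed $V_{t_1}$. The corresponding $\omega_j$ generate the
field of definition of $V_{t,\Omega}\cap\fp$, which has the same algebraic
closure as that of $Z$. So $F$ has transcendence degree $c$.

Evaluation at $x$ gives the identity of rational functions
\begin{equation}\label{ident}
f^\kappa=\sum\nolimits_j\lambda_j(f)\,s_j^\kappa
\end{equation}
for $f\in V_t$, and hence for $f\in V_{t,\Omega}$. For $f\in V$ the relation
\eqref{rel} can be taken over the field generated by the $\omega_j$, and its
$\kappa$-th power is a relation over $F$. By \eqref{ident},
$V\subset\sum F^{1/\kappa}s_j$, so $\dim_FFV\leq N\kappa^c$. The rest of i)
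follows from Lemma \ref{contract}.

For ii), note that $y$ is a smooth point and $\cO_y\to\cO_x$ is faithfully
flat. By \eqref{ident} and Lemma \ref{thick} ii),
$\fp^{[\kappa]}\subset\fm_y\cO_x$. Let $f\in W_x(Q)$. By \eqref{deep} and the
shape of $\Delta'_j$,
\begin{equation*}
\lambda_j(f)\in\fp^{[\kappa M]}\cap\cO_y\subset\fm_y^M.
\end{equation*}
By \eqref{ident}, the common zeros of these elements of $\Lambda_\Omega$ pull
back into $Z$ near $x$. So $y$ is an isolated common zero. Every curve through
$y$ therefore has degree at least $M$ times its multiplicity there. In other
words, the Seshadri constant of $\cO_Y(1)$ at $y$ is at least $M$. This constant
is the limit of $1/j$ times the order of the jets generated by $\cO_Y(j)$
(\cite[5.1.17]{La}; the proof holds in any characteristic).
\end{proof}

Put $b_1=\sigma^{t_1}b$ and $m_0=t_1l$. Then $b_1\Lambda\subset R_{m_0}$ and
$m_0\leq Ch$.

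\begin{lemma}\label{dpos}
$d>0$.
\end{lemma}

\begin{proof}
Otherwise $K$ is finite over $F$. Take $q$ large and $j=\lceil2npq/M\rceil$.
Then $\Lambda_\Omega^j$ maps onto $\cO_y/\fm_y^{[pq]}$, which says that
$\Lambda^j$ spans $F$ over $F^{pq}$. We have $b_1^j\Lambda^j\subset R_{jm_0}$ and
$jm_0\leq qh/2$. Since $\sigma\in R_l\cap R_{l+1}$, we have $FR_m=K$ for all
large $m$. So $R_{qh-1}$ spans $K$ over $K^{pq}$. Applying $\tau^e$, we find that
$R_{h-1}$ spans $K$ over $K^p$. This contradicts the choice of $h$.
\end{proof}

\section{Jets along the fibers}\label{jets}

Suppose $c>0$, and let $y_1,\dots,y_c\in\Lambda$ be a $p$-basis of $F$. Let
$\fd$ be the kernel of the multiplication $K\otimes_kF\to K$. The completion
along $\fd$ is $K[[\xi]]$, where $K=K\otimes1$ and
$\xi_j=1\otimes y_j-y_j\otimes1$. For integers $\lambda\geq0$ put
\begin{equation*}
\cF^\lambda_m=\bigl\{f\in K:\ f\xi^J\in R_m\otimes F+\fd^{|J|+1}
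\text{ whenever }|J|\leq\lambda\bigr\}.
\end{equation*}
This is a decreasing multiplicative filtration of the ring $\cF^0=FR$ by
homogeneous ideals. If $\cF^\lambda_m\neq0$, some section of $-mK_{X_F}$ has
order $\lambda$ at the regular point $\fd$ of $X_F$. So $\lambda$ is at most a
multiple of $m$, the multiple depending on $X$.

\begin{lemma}\label{filt}
i) $\tau^e\bigl(\cF^{q\lambda+c(q-1)}_{qm+q-1}\bigr)\subset\cF^\lambda_m$.

ii) $b_1^j\in\cF^{\lfloor jM/2\rfloor}_{jm_0}$ for all large $j$.
\end{lemma}

\begin{proof}
Consider the $e$-th iterate of the trace for the form
$\eta\wedge d(1\otimes y)=\eta\wedge d\xi$. By the first expression it maps
$R_{qm+q-1}\otimes F$ to $R_m\otimes F$. By the second it maps
$f\xi^{qJ}(\xi_1\cdots\xi_c)^{q-1}$ to $\tau^e(f)\xi^J$, and it maps terms of
higher order into $\fd^{|J|+1}$. This gives i). Part ii) is Lemma
\ref{fib} ii), multiplied by $b_1^j$.
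\end{proof}

So for a large $q$ there is a nonzero
\begin{equation*}
g_0\in R_{m_1}\cap\cF_{m_1}^{c(q-1)},\qquad \frac{m_1}{q-1}\leq\frac{Ch}M.
\end{equation*}
If $c=0$, take instead $q=p$, $g_0=1$, $m_1=0$. We keep this $q$ until the end
of \S\ref{val}. Define an additive operator $\psi$ on $K[u^{\pm1}]$ by
\begin{equation*}
\psi(fu^m)=\tau^e(g_0f)\,u^{m'}\quad\text{if }m+m_1=qm'+q-1,
\end{equation*}
and $\psi(fu^m)=0$ if there is no such integer $m'$. Then
$\psi(g^qf)=g\,\psi(f)$ and $\psi(FR)\subset FR$. When $c>0$,
\begin{equation}\label{psiF}
\psi(\cF^{q\lambda})\subset\cF^\lambda.
\end{equation}

\section{From filtrations to valuations}\label{val}

In this section elements of $FR$ are taken to be homogeneous. Let
$(\cG^\lambda)_{\lambda\geq0}$ be a decreasing multiplicative filtration of
$\cG^0=FR$ by homogeneous ideals. Put
\begin{equation*}
\mu(f)=\sup\{\lambda:f\in\cG^\lambda\},\qquad
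\bar\mu(f)=\lim_{j\to\infty}\mu(f^j)/j.
\end{equation*}

\begin{lemma}\label{shilov}
Suppose that $\mu(f)$, for $f\neq0$, is at most a multiple of $\deg f$, the
multiple being allowed to depend on $X$. Suppose also that, for some $A\geq0$,
\begin{equation}\label{compat}
\mu(\psi f)\geq\mu(f)/q-A\qquad(f\in FR).
\end{equation}
Let $g\in R$ be a nonzero multiple of $g_0u^{m_1}\cdot\sigma u^l$. Then there are
a valuation $v$ of $K$, trivial on $F$, with $\Phi(v)<\infty$, and a number
$\beta$, such that
\begin{gather*}
\Phi(v)+\beta\leq2A+\frac{Ch}M\bigl(T(v)+\beta\bigr),\qquad
0\leq\beta\leq\frac{\bar\mu(g)}{\deg g},\\
\mu(f)\leq\bigl(T(v)+\beta\bigr)\deg f\qquad(0\neq f\in R).
\end{gather*}
\end{lemma}

\begin{proof}
We first show that $\bar\mu$ satisfies \eqref{compat}, by a form of the usual
conductor argument. Given $f\neq0$ and a real $\lambda<\bar\mu(f)$, put
\begin{equation*}
\nu(f')=\inf_{j\geq0}\bigl(\mu(f'f^j)-j\lambda\bigr)>-\infty.
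\end{equation*}
Then $\nu\leq\mu$, so that $\nu(f'^q)\geq q\nu(f')$. Also
$\nu(f'f)\geq\nu(f')+\lambda$. Since $\psi(f')f^j=\psi(f'f^{qj})$, the function
$\nu$ satisfies \eqref{compat}. Therefore
\begin{equation*}
\nu(f'\psi f)=\nu\bigl(\psi(f'^qf)\bigr)\geq\nu(f')+\lambda/q-A.
\end{equation*}
By induction $\mu((\psi f)^j)\geq\nu(1)+j(\lambda/q-A)$, which is what we need.

Next we follow the construction of points of a Berkovich spectrum \cite{Be}.
Consider the functions $\mu'\geq\bar\mu$ with values in $[0,\infty]$ that agree
with $\bar\mu$ at $g$, satisfy \eqref{compat}, and satisfy
\begin{equation*}
\mu'(f+f')\geq\min\{\mu'(f),\mu'(f')\},\quad
\mu'(ff')\geq\mu'(f)+\mu'(f'),\quad \mu'(f^j)=j\mu'(f).
\end{equation*}
The function $\bar\mu$ is one of them, and by Zorn's lemma there is a maximal
one, $\tilde v$. If $\tilde v(f')<\infty$, the function
\begin{equation*}
f\mapsto\lim_j\bigl(\tilde v(ff'^j)-j\tilde v(f')\bigr)
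\end{equation*}
is at least $\tilde v$ and has all these properties, except perhaps the value
at $g$. For $f'=g$ that value is right, so by maximality
$\tilde v(fg)=\tilde v(f)+\tilde v(g)$ for all $f$. Then the value at $g$ is right
for every $f'$, and so $\tilde v$ is multiplicative.

The elements with $\tilde v=\infty$ span a $\psi$-stable prime ideal not
containing $g$. Invert $g_0u^{m_1}$ and $\sigma u^l$. The ring $FR$ becomes
$\cB[u^{\pm1}]$, where $\cB=F\cA[1/g_0]$ is a Noetherian domain. Our ideal comes
from a proper ideal $\fq\subset\cB$ with $\tau^e\fq\subset\fq$. By \eqref{exp},
$\fq\subset\fq^q$, so $\fq=0$.

Hence $\tilde v(fu^m)=v(f)+m\delta$ for a valuation $v$ of $K$ and a real
$\delta$. Since $\tilde v\geq0$, $v$ is trivial on $F$. Clearing denominators by
$q$-th powers extends \eqref{compat} for $\tilde v$ to $K[u^{\pm1}]$. Apply it to
$(f/g_0)u^{q-1-m_1}$, $f\in K$. By the sharpness of \eqref{tr},
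\begin{equation*}
(q-1)\bigl(a_v(\eta)+\delta\bigr)\leq qA+\tilde v(g_0u^{m_1}).
\end{equation*}
Put $\beta=\delta+\phi(v)$. Then $a_v(\eta)+\delta=\Phi(v)+\beta$. Moreover
$\beta$ and $T(v)+\beta$ are the infimum and supremum of $\tilde v(f)/\deg f$ on
$R$. All the assertions follow.
\end{proof}

\section{Split valuations}\label{split}

Call a valuation $v$ of a field $L$ \textit{split} if there is an additive map
$\pi:L\to L$ with
\begin{equation*}
\pi(1)=1,\qquad\pi(g^pf)=g\,\pi(f),\qquad v(\pi f)\geq v(f)/p.
\end{equation*}
The link between Frobenius and Abhyankar valuations goes back to Datta and
Smith \cite{DS,D}.

\begin{lemma}\label{abh}
Let $L$ be finitely generated over a field $L_0$ with $[L_0:L_0^p]<\infty$. Let
$v$ be a split valuation of $L$, trivial on $L_0$. Then $v$ dominates a regular
local ring of a model of $L/L_0$ that has regular parameters with rationally
independent values.
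\end{lemma}

\begin{proof}
For $g\neq0$ the map $f\mapsto g\,\pi(f/g)^p$ is an $L^p$-linear projection onto
$L^pg$ that does not decrease $v$. By induction on the dimension of subspaces,
$L$ has a $v$-orthogonal basis over $L^p$. So the value group $\Gamma_v$ and
residue field $k_v$ satisfy
\begin{equation*}
[\Gamma_v:p\Gamma_v]\,[k_v:k_v^p]=[L:L^p]
=p^{\operatorname{trdeg}L/L_0}[L_0:L_0^p].
\end{equation*}
The first factor is at most $p^{\dim\Gamma_v\otimes\mathbb Q}$, and the second is
at most $p^{\operatorname{trdeg}k_v/L_0}[L_0:L_0^p]$. Thus equality holds in
Abhyankar's inequality
\begin{equation*}
\dim\Gamma_v\otimes\mathbb Q+\operatorname{trdeg}k_v/L_0
\leq\operatorname{trdeg}L/L_0.
\end{equation*}
For such valuations the conclusion is Cutkosky's local uniformization theorem
\cite{Cu}, which holds over any ground field.
\end{proof}

\section{Bounding log discrepancies from below}\label{margin}

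Boldface letters denote ultraproducts. A finitely generated
$\mathbf F$-algebra \textit{spreads out} to a sequence of $F$-algebras, by
reading its equations for each $i$. This preserves primality and dimension of
ideals, and Hilbert functions (see \cite{DSch}). Let $K^\sharp\subset\mathbf K$ be
the subfield generated by $\mathbf F$ and $\mathbf V$. By Lemma \ref{fib} i) it is
finitely generated of transcendence degree $d$ over $\mathbf F$. So its models
spread out to models of $K/F$. It contains $\mathbf V_t$ for each fixed $t$.

Fix $t_2\geq\max\{ct_1+2,(n+1)(p-1)\}$, so that $s\in V_{t_2}$. We have
$F=\sum F^qy^J$ and $b^{cq}y^JV_q\subset V_{(ct_1+1)q}$. So by Lemma
\ref{contract}
\begin{equation}\label{Fcomp}
\text{elements of $FV_q$ have their components of level $q$ in
$b^{-c}FV_{t_2}$.}
\end{equation}
In particular $K^\sharp$ is stable under $\tau$ and the $\partial/\partial z_j$.

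For a valuation $v$ trivial on $F$ put
\begin{equation*}
\|v\|=\max\{|v(f)|:0\neq f\in FV_{t_2}\}.
\end{equation*}
Using $s$, we get $a_v(\eta)\leq\Phi(v)+\|v\|$. Given $0\neq f\in FV_t$, expand it
at a level $q$ with $t\leq q\leq pt$. By \eqref{Fcomp}, formula \eqref{exp} bounds
$v(f)$ from below and \eqref{tr} bounds it from above:
\begin{equation}\label{izumi}
|v(f)|\leq Ct\,\bigl(\|v\|+\max\{\Phi(v),0\}\bigr).
\end{equation}

Suppose that $\|v\|\leq C$ and $\Phi(v)\leq C$. Then $v^\sharp=\lim v$ is a
valuation of $K^\sharp$, trivial on $\mathbf F$. Suppose that it is nontrivial and
split. Lemma \ref{abh} gives a regular local ring $\cO^\sharp$ with parameters
$\zeta_1,\dots,\zeta_\rho$. As $[\mathbf F:\mathbf F^p]=p^c$, a $p$-basis of its
residue field lifts to $n-\rho$ units $\zeta_{\rho+1},\dots,\zeta_n$. Spreading out,
we get a regular local ring $\cO$ of a model of $K$, on which
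$d\zeta_1,\dots,d\zeta_n$ are a basis of the differentials over $k$. Put
\begin{equation*}
\theta=d\log\zeta_1\wedge\dots\wedge d\log\zeta_n.
\end{equation*}

\begin{lemma}\label{approx}
In this situation $\lim\bigl(\Phi(v)-a_v(\theta)\bigr)>0$.
\end{lemma}

\begin{proof}
For $\gamma\in\mathbb R_{>0}^\rho$ let $w_\gamma$ be the monomial valuation on
$\cO$ with weights $\gamma$. Let $\gamma_0$ be the vector of the
$v^\sharp(\zeta_j)$, $j\leq\rho$. Each element of $\cO^\sharp$ is a finite sum of
distinct monomials with unit coefficients. So for nonzero $f\in K^\sharp$ the
function $\gamma\mapsto w_\gamma(f)$ is fixed and piecewise linear, and
$w_{\gamma_0}(f)=v^\sharp(f)$. The quotient $g=\eta/\theta$ lies in $K^\sharp$. Put
\begin{equation*}
G(\gamma)=w_\gamma(g)-\phi(w_\gamma).
\end{equation*}
Since $\Phi(v)-a_v(\theta)=v(g)-\phi(v)$, it suffices to prove the following two
statements.

\smallskip
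Step One: $\phi(w_{\gamma_0})\geq\phi(v)-o(1)$.

Fix an integer $N$. Let $0\neq f\in R_m$, take $q$ large, and put
$j=\lfloor Nq/m\rfloor$. The components of $f^j$ of level $q$ lie in
$V_{(n+1)N+1}$. On this space $v$ and $w_{\gamma_0}$ differ by at most $1$, because
they have the same limit on $K^\sharp$. By \eqref{exp} and \eqref{tr},
\begin{equation*}
j\,w_{\gamma_0}(f)\geq q\min_Jv\bigl((f^j)_J\bigr)-Cq\geq j\,v(f)-2Cq,
\end{equation*}
with $C$ independent of $N$. Letting $q\to\infty$ gives
$\phi(w_{\gamma_0})\geq\phi(v)-2C/N$.

\smallskip
Step Two: $\lim G(\gamma_0)>0$.

Choose $0\neq\chi\in\cO^\sharp$ with $\chi V\subset\cO$. By Lemma \ref{contract}
there is a fixed integer $N_0$ with $\chi^{N_0m}R_m\subset\cO$ for all $m$. So
$\phi(w_\gamma)+N_0w_\gamma(\chi)$ is a nonnegative concave function of $\gamma$.
Using $s$, we see that it is at most a fixed continuous function. Hence $G$ has
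a bounded Lipschitz constant $C$ on a fixed neighborhood of $\gamma_0$.

If $\gamma$ is integral, $w_\gamma$ is a positive integral multiple of a prime
divisor over $X$ along which $\theta$ has a simple pole. Then
$G(\gamma)=\Phi(w_\gamma)\geq\epsilon$ by \eqref{eps}. We finish by Diophantine
approximation, as in the toric case \cite{BB}. By Dirichlet's theorem there are a
fixed integer $N>0$ and an integral $\gamma$ with
$|\gamma-N\gamma_0|\leq\epsilon/2C$ and with $\gamma/N$ in our neighborhood. As $G$
is homogeneous, $NG(\gamma_0)\geq\epsilon/2$.
\end{proof}

\begin{lemma}\label{lower}
For all valuations $v$ trivial on $F$,
\begin{equation*}
\|v\|\leq C\,\Phi(v)\qquad\text{and}\qquad h\,T(v)\leq C\,\Phi(v).
\end{equation*}
\end{lemma}

\begin{proof}
If the first inequality fails, there is a $v$ with $\|v\|=1$ and
$\Phi(v)\leq o(1)$. Then $v^\sharp$ is nontrivial, since $\dim_FFV_{t_2}$ is
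bounded. By \eqref{tr},
\begin{equation*}
p\,v\bigl(\tau(sf)\bigr)\geq v(f)+v(s)-(p-1)a_v(\eta)\geq v(f)-(p-1)\Phi(v).
\end{equation*}
So $f\mapsto\tau(sf)$ splits $v^\sharp$. As $a_v(\theta)\geq0$, this contradicts
Lemma \ref{approx}. For the second inequality, apply \eqref{izumi} to
$f^l/\sigma^m\in V_m$, where $f\in R_m$.
\end{proof}

\section{Bounding denominators}\label{denom}

In this section and the next we assume that
\begin{equation}\label{star}
\text{$X$ is an $\epsilon$-lc Fano variety, $c=0$, and $h$ is bounded.}
\end{equation}
Then $F=k$. By \S\ref{coord} and Lemma \ref{thick} iii),
$(2l)^{-n}\leq(-K_X)^n\leq C$.

\begin{lemma}\label{den}
There is a fixed $N$ such that the pullback of $NK_X$ to every normal
birational model over $X$ has integer coefficients.
\end{lemma}

\begin{proof}
The coefficient of a prime divisor $E$ in the pullback of $\dv\eta$ is
$\phi(E)$. Let $r$ be its denominator. Choose integers $e_1>0$ and $e_2$ with
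$e_1\phi(E)+e_2=1/r$. They are coprime, so there are $e_3,e_4$ with
$e_1e_4-e_2e_3=1$. At a general closed point of $E$ take local coordinates
$\varpi,\zeta_2,\dots,\zeta_n$, with $E=\{\varpi=0\}$. Make the birational
substitution
\begin{equation*}
\varpi=\zeta_0^{e_1}(1+\zeta_1)^{e_3},\qquad u=\zeta_0^{e_2}(1+\zeta_1)^{e_4}.
\end{equation*}
It embeds $R$ in $k[[\zeta_0,\dots,\zeta_n]]$, with $R_mu^m$ divisible by
$\zeta_0^{\lceil m/r\rceil}$. So it extends to $\hat R=\prod R_mu^m$. Let
$I_\lambda\subset\hat R$ be the preimage of $(\zeta_1,\dots,\zeta_n)^\lambda$. Let
$\cG^\lambda\subset R$ be spanned by the terms of lowest degree of the elements of
$I_\lambda$.

We check the hypotheses of Lemma \ref{shilov}. The order of power series is a
divisorial valuation centered at the vertex of the normal variety
$\operatorname{Spec}R$. By Izumi's theorem \cite{Re} it is at most a multiple of
the order at the vertex, on $R$ and so on $\hat R$. Thus $\mu(f)$ is at most a
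multiple of $\deg f$. Next, $\psi$ is the trace for the form $\eta\wedge du$, which
is $d\zeta_0\wedge\dots\wedge d\zeta_n$ times a unit and a power of $\zeta_0$. Hence
$\psi(I_{p(\lambda+n)})\subset I_\lambda$, and \eqref{compat} holds with $A=n+1$.

Lemmas \ref{shilov} and \ref{lower} now give $\mu(f)\leq C\deg f$. So for
$\lambda=\lceil Cm\rceil$ the elements of $I_\lambda$ have no terms of degree less
than $m$. Take $m$ sufficiently divisible and $f\in R_mu^m$ general. Then $f$ is
$\zeta_0^{m/r}$ times a unit. So $\hat R/I_\lambda$ is a submodule of a free
$k[[f]]$-module of rank $\frac mr\binom{\lambda+n-1}n$, and
\begin{equation*}
\sum_{j<m}\dim R_j\leq\dim\hat R/(I_\lambda,f)\leq\frac mr\binom{\lambda+n-1}n.
\end{equation*}
Letting $m\to\infty$ gives $r\,(-K_X)^n\leq C$. So $r$ is bounded.
\end{proof}

\begin{lemma}\label{integral}
The degree $(-K_X)^n$ is fixed. The number of components of $D$, counted with
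multiplicity, is bounded.
\end{lemma}

\begin{proof}
Let $G$ be a $\mathbb Q$-Cartier divisor on a normal projective variety that is
integral on every model over it, and let $E$ be a prime divisor. Add a principal
divisor to remove $E$ from $G$. We claim that the restriction of $G$ to the
normalization of $E$ is again integral on every model. Indeed, a divisor over
$E$ appears in codimension two on some model of the ambient variety. By
resolution of excellent surfaces \cite{Li}, we can make that model and the strict
transform of $E$ regular at its generic point. There the pullback of $G$ is
Cartier, which proves the claim.

By induction on dimension, the top self-intersections of $G$ and $G|_E$ are
integers. Take $G=-NK_X$, and note that $D\cdot G^{n-1}$ is bounded.
\end{proof}

\section{Bounding the anticanonical ring}\label{ring}

We keep the assumption \eqref{star}. The ring $\cA$ spreads out from
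$\cA^\sharp=\mathbf k[\mathbf V]$. Put $R^\sharp=\bigoplus_m\mathbf R_mu^m$.

\begin{lemma}\label{divs}
Each component $E$ of $D$ spreads out from a prime divisor on a smooth affine
model of $K^\sharp$.
\end{lemma}

\begin{proof}
We have $\Phi(E)=1$, so by Lemma \ref{lower} the limit $v^\sharp$ of $\ord_E$
exists. It takes integer values. It is nontrivial, because $D$ is ample and
$\cA=k[V]$, so that some element of $V$ has a pole along $E$. Since $a_E(\eta)$ is
bounded above, $v^\sharp$ attains a maximum on $\{s'\in K^\sharp:\tau s'=1\}$. If it
does so at $s'$, then $f\mapsto\tau(s'f)$ splits $v^\sharp$.

So Lemma \ref{approx} applies, with $\rho=1$, and the nonnegative integer
$a_E(\theta)$ is zero. Thus $\theta$ has a nonzero residue along $E$, and
$\zeta_2,\dots,\zeta_n$ are algebraically independent on $E$. The center of $E$ on
the spread-out model is therefore the prime divisor $\zeta_1=0$.
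\end{proof}

We now compare $R^\sharp$ with $R$ by specialization, in the spirit of Matsusaka
\cite{Ma}.

\begin{lemma}\label{spec}
For almost all $i$ there are a valuation ring $S'$ of $\mathbf k$, a homomorphism
$S'\to k$, and a graded $S'$-algebra $\mathcal R$ with finite free graded pieces,
such that $\mathcal R\otimes\mathbf k=R^\sharp$ and $R'=\mathcal R\otimes k$ is a
$\psi$-stable subring of $R$.
\end{lemma}

\begin{proof}
For each component $E_j$ of $D$, Lemma \ref{divs} gives an affine domain $\cB_j$
over $\mathbf k$ and a prime element $\varpi_j$ defining $E_j$. We may assume
$\cA^\sharp\subset\cB_j[1/\varpi_j]$. The integers $e_j=\ord_{E_j}\eta$ are fixed,
and
\begin{equation*}
\mathbf R_m=\cA^\sharp\cap\bigcap\nolimits_j\varpi_j^{me_j}\cB_j.
\end{equation*}
After spreading out, the same formula describes $R_m$ for all $m$.

Choose a finitely generated subring $S\subset\mathbf k$ over which these data and
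the $z_j$ are defined. Arrange that $\cA_S$, $\cB_{j,S}$ and $\cB_{j,S}/\varpi_j$ are
free over $S$, and that $\cA_S$ contains the components of level $p$ of its
generators. For almost all $i$ there is a homomorphism $S\to k$ giving the data on
$X$. Extend it to a valuation ring $S'$ of $\mathbf k$, and put
\begin{equation*}
\mathcal R_m=\mathbf R_m\cap\cA_{S'}.
\end{equation*}
This is a finite free direct summand of $\cA_{S'}$. By flatness it lies in each
$\varpi_j^{me_j}\cB_{j,S'}$. So $\mathcal R_m\otimes k$ embeds in $R_m$.

The ring $\sum_J\cA_{S'}^pz^J$ contains the perfect ring $S'$ and the generators of
$\cA_S$, so it equals $\cA_{S'}$. Hence $\tau$ preserves $\cA_{S'}$ and commutes with
specialization.
\end{proof}

\begin{lemma}\label{bdd}
Suppose that $X$ is globally $F$-regular, or that $rK_X$ is Cartier for a fixed
$r$. Then a fixed multiple of $-K_X$ is Cartier and very ample.
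\end{lemma}

\begin{proof}
In the first case put $r=1$. We claim that $R'_m=R_m$ whenever $r$ divides $m$.

\smallskip
Case One: $X$ is globally $F$-regular.

Lemma \ref{contract} gives $\dim V_{qt}\leq q^n\dim V_{t+1}$. Letting $q\to\infty$,
\begin{equation*}
\dim R_{(t+1)l}\geq(tl)^n(-K_X)^n/n!\qquad\text{for all }t.
\end{equation*}
The degree is fixed by Lemma \ref{integral}. So the same inequality holds for
$R^\sharp$, and hence for $R'$. As $R'_{l+1}\neq0$, the codimension of $R'_m$ in
$R_m$ is $o(m^n)$ as $m\to\infty$, for each $X$ separately.

By global $F$-regularity there are $q'=p^{e'}$ and $g\in R_{q'-1-(2n+1)l}$ with
$\tau^{e'}(\sigma^{2n+1}g)=1$. Suppose $f\in R_m\setminus R'_m$. Let $\ell$ be a
linear form on $R_m$ with $\ell(R'_m)=0$ and $\ell(f)=1$. For large $q$ put
$m'=nql$ and $m''=qq'(m+1)-1-m'$, and consider the pairing
\begin{equation*}
R_{m'}\times R_{m''}\to k,\qquad
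(P,P')\mapsto\ell\bigl(\tau^{e+e'}(PP')\bigr)^{qq'}.
\end{equation*}
It is bilinear and vanishes on $R'_{m'}\times R'_{m''}$, so its rank is $o(q^n)$.
But the $q^n$ pairs of elements
\begin{equation*}
P_J=\sigma^{nq}z^J\in R_{m'},\qquad
P'_J=\sigma^{(n+1)q}(z_1\cdots z_n)^{q-1}z^{-J}g^qf^{qq'}\in R_{m''}
\end{equation*}
give the identity matrix. This contradiction proves the claim.

\smallskip
Case Two: $rK_X$ is Cartier.

Ample line bundles on a split variety have no higher cohomology \cite{BK}. So
$\dim R_{mr}$, for $m\geq1$, is a polynomial of degree $n$ in $m$. Its values at
$m=1,\dots,n+1$ are bounded, so the polynomial is fixed. Thus
$\dim R_{mr}=\dim\mathbf R_{mr}=\dim R'_{mr}$.

\smallskip
In both cases the $r$-th Veronese subring of $R'$ is finitely generated. By
Nakayama's lemma, so is that of $R^\sharp$. The latter spreads out to a domain of
dimension $n+1$ mapping to $R$. The image contains $R_{2lr}$, which defines a
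birational map, so the homomorphism is injective. Comparing Hilbert functions, we
see that the image is the whole $r$-th Veronese subring of $R$. That ring is thus
generated by boundedly many elements of bounded degree.
\end{proof}

\section{Plan and end of the proof}\label{end}

\subsection{The plan}

If Theorem \ref{main} fails, there is a sequence of varieties along which one of
the quantities in it tends to infinity. So it suffices to bound these quantities
along an arbitrary sequence.

In \S\S\ref{coord}--\ref{base} we found a rational fibration of $X$, with base
field $F$ of transcendence degree $c$. With respect to $-hK_X$ its fibers have
positive dimension and bounded degree, while its base separates jets of
unbounded order. By \S\ref{val}, a filtration of $FR$ that is compatible with the
trace yields a valuation on the generic fiber whose log discrepancy is under
control. By \S\ref{margin}, the splitting and the $\epsilon$-lc condition force
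the orders of anticanonical sections along such a valuation to be small. We play
these two facts against each other, first to bound $h$ and then to show that
$c=0$.

\subsection{Bounding $h$}

Filter $FR$ by the powers of $su^{p-1}$. Then \eqref{compat} holds with $A=1$.

Since $d>0$ by Lemma \ref{dpos}, some $f^{p-1}/s^m$ with $f\in R_m$ is
transcendental over $F$. Choose a valuation $w$, trivial on $F$, that is negative
on it. The valuation $\tilde w(fu^m)=w(f)-m\phi(w)$ is nonnegative on $FR$ and
positive on $su^{p-1}$. So $\bar\mu$ is at most a multiple of $\tilde w$. By the
definition of $\phi(w)$, we can then choose $g$ in Lemma \ref{shilov} with
\begin{equation*}
\frac{\bar\mu(g)}{\deg g}\leq\frac1{2(p-1)}.
\end{equation*}
The resulting $v$ and $\beta$ satisfy $T(v)+\beta\geq1/(p-1)$, so
\begin{equation*}
T(v)\geq\frac1{2(p-1)}\geq\beta.
\end{equation*}
By Lemmas \ref{lower} and \ref{shilov}, $T(v)$ is finite and
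\begin{equation*}
h\,T(v)\leq C\,\Phi(v)\leq C+\frac CM\,h\,T(v).
\end{equation*}
As $M\to\infty$, the number $hT(v)$ is bounded. Therefore $h$ is bounded.

\subsection{The contradiction when $c>0$}

Suppose $c>0$. By \eqref{psiF}, Lemma \ref{shilov} applies to the filtration $\cF$
with $A=1$. With Lemma \ref{lower}, it gives a valuation for which $T(v)$ is finite
and
\begin{equation*}
T(v)+\beta\leq C\bigl(\Phi(v)+\beta\bigr)\leq C+\frac CM\bigl(T(v)+\beta\bigr).
\end{equation*}
So $T(v)+\beta$ is bounded. On the other hand, Lemma \ref{filt} ii) gives
\begin{equation*}
T(v)+\beta\geq\frac M{2m_0}\to\infty.
\end{equation*}
Hence $c=0$.

\subsection{Conclusion}

Now $Z=U_\Omega$, and Lemma \ref{thick} iii) bounds $\vol(-K_X)$. The system
$|-2lK_X|$ is birational, and $l$ is bounded. Since $F=k$, Lemma \ref{lower} gives
$T(E)\leq C\,\Phi(E)$ for every prime divisor $E$ over $X$. When $-K_X$ is ample,
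this is the assertion about $(X,\Gamma/C)$. Part i) is proved.

A globally $F$-regular variety is Frobenius split, and a klt variety with $rK_X$
Cartier is $(1/r)$-lc. So in parts ii) and iii) the assumption \eqref{star} holds.
Lemma \ref{bdd} and the bound on the degree then give both parts. \qed

\end{document}
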